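\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\per}{\operatorname{Per}_1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}

\title{Limits of Quadratic Rational Maps:\\ The Neutral Slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over the disk of attracting multipliers, the boundary of the Cantor locus of quadratic rational maps is a holomorphic motion of the boundary of the Mandelbrot set. We follow this motion to the unit circle. Almost every leaf, for harmonic measure, extends continuously to the closed disk minus $\{\pm1\}$, with no restriction on the rotation number or the direction of approach.

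The limit also remembers the leaf. For every irrational $\theta$, Cremer rotation numbers included, the boundary values give an isomorphism of measure spaces from the Mandelbrot set with its harmonic measure onto the line $\per(e^{2\pi i\theta})$ with its bifurcation measure. At a nontrivial root of unity the same holds once one limb is removed. In any degree, the method shows that when a stable family converges at a H\"older rate, its conjugacies converge almost everywhere to an isomorphism of the measures of maximal entropy.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We use the coordinates of Milnor \cite{Mi} and Uhre \cite{Uh} on the moduli space ${\bf rat}_2$ of quadratic rational maps. The class $\Gamma_{\lambda,\sigma}$ has one fixed point of multiplier $\lambda$, and $\sigma$ is the product of the other two fixed point multipliers. For fixed $\lambda$ these classes fill the line $\per(\lambda)$.

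For $\lambda\in\D$, let $M^\lambda$ be the compact set of those $\sigma$ for which the Julia set is connected. Its complement $\mathcal R^\lambda$ is connected, and consists of the parameters for which both critical points are attracted to the marked fixed point \cite{GK,Mi}. The \emph{Cantor locus} is the hyperbolic component $\mathcal R=\bigcup_{\lambda\in\D}\{\lambda\}\times\mathcal R^\lambda$. The line $\per(0)$ is the family $Q_c(z)=z^2+c$, with $\sigma=4c$, so $M^0=4M$, where $M$ is the Mandelbrot set.

The boundary of $\mathcal R$ has two parts. The part over $\D$ is swept out by a holomorphic motion of $\partial M$. The other part lies in the \emph{neutral slices} $\per(\omega)$, $|\omega|=1$, and is much less well understood.

Most of what is known concerns roots of unity. Petersen \cite{Pe} showed that a limb of $M^\lambda$ escapes to infinity as $\lambda$ tends to $e^{2\pi ip/q}$ subhorocyclically. Epstein \cite{Ep} described the degenerating maps. Uhre \cite{Uh} found the subhorocyclic limits of maps in $\mathcal R$ with a fixed dynamical marking. Petersen and Roesch \cite{PR} proved that the connectedness locus of $\per(1)$ is homeomorphic to $M$.

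At irrational rotation numbers, Yampolsky and Zakeri \cite{YZ} mated Siegel polynomials of bounded type. Dudko and Luo \cite{DL} used renormalization bounds to describe maps with two neutral fixed points. In both cases the second critical point is tied to another non-repelling cycle.

Our aim is to describe every neutral slice, up to a null set of its bifurcation measure, as a limit of the Mandelbrot set.

\paragraph{Markings on the boundary.}
A point $c\in\partial M$ labels one leaf $\lambda\mapsto\sigma_c(\lambda)$ of the holomorphic motion. We regard $c$ as the \emph{marking} of the maps on that leaf. There are two questions. Does a fixed marking give a limit when $\lambda$ tends to $\omega$? Can the marking be recovered from the limit? For Kleinian groups, these correspond to the convergence and uniqueness parts of the classification by end invariants.

Fatou's theorem gives each leaf a radial limit at almost every $\omega$. It says nothing about a prescribed $\omega$, about tangential approach, or about the second question.

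\subsection{Short summary of results}

We answer both questions affirmatively for almost every marking. Typical leaves are continuous up to the unit circle (Theorem \ref{thm:1}). At every point of the circle, their finite limits are distinct and are distributed according to the bifurcation measure (Theorem \ref{thm:2}). Along a typical leaf the conjugacies between Julia sets converge as well (Theorem \ref{thm:3} and Corollary \ref{cor:conj}).

These are measure-theoretic statements. We do not prove that all leaves converge, and we do not obtain a topological model of the neutral slices.

\section{Statement of results}

\paragraph{The holomorphic motion.}
We normalize $dd^c$ so that $dd^c\log|z|$ is the unit mass at $0$. Let $\mu(f)$ be the measure of maximal entropy of a rational map $f$, and let $L$ be its Lyapunov exponent. The \emph{bifurcation measure} of $\per(\lambda)$ is
\[
\mu_\lambda=2\,dd^c_\sigma L(\Gamma_{\lambda,\sigma}).
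\]
Its support is the bifurcation locus of that line \cite{De}. Let $m$ be the harmonic measure of $M$.

We start from a theorem of Bassanelli and Berteloot \c{}\!\cite{BB}. There are holomorphic functions $\sigma_c:\D\to\C$, $c\in\partial M$, with $\sigma_c(0)=4c$. They form a holomorphic motion whose image at time $\lambda$ is $\partial M^\lambda$, and
\begin{equation}\label{eq:BB}
2\,dd^cL=\int[\sigma_c]\,dm(c)\qquad\text{on }\D\times\C .
\end{equation}
Here $[h]$ denotes the current of integration over the graph of $h$.

\subsection{Main result 1: Extension of the leaves}

\begin{theorem}\label{thm:1}
For $m$-almost every $c$, the leaf $\sigma_c$ extends to a continuous map $\overline\D\setminus\{\pm1\}\to\CC$.
\end{theorem}

One null set serves for all boundary points and all modes of approach. The points $\pm1$ are left out because they are the only neutral multipliers at which a Julia set can lie in a circle. They are included in the next theorem.

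\subsection{Main result 2: The limit determines the marking}

A holomorphic map $h$ on $\D$ has the \emph{H\"older limit} $h_*$ at $\omega\in\Sone$ if, in each Stolz angle at $\omega$, we have $|h(\lambda)-h_*|=O(|\lambda-\omega|^\gamma)$ for some $\gamma>0$. Let $M_{p/q}$ denote the $p/q$-limb of $M$. Put
\[
X_\omega=\begin{cases}\partial M\setminus M_{-p/q}&\text{if $\omega=e^{2\pi ip/q}$ is a root of unity of order $q\ge2$,}\\ \partial M&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:2}
Let $\omega$ be any point of $\Sone$. For $m$-almost every $c\in X_\omega$, the leaf $\sigma_c$ has a finite H\"older limit $\sigma_c(\omega)$. The map $c\mapsto\sigma_c(\omega)$ is injective off a null set, and is an isomorphism of measure spaces
\[
(X_\omega,m)\longrightarrow(\per(\omega),\mu_\omega).
\]
\end{theorem}

The following consequence is a counterpart, for all neutral slices, of the accessibility result in \cite{Uh}.

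\begin{cor}\label{cor:access}
For every $\omega\in\Sone$, $\mu_\omega$-almost every point of $\per(\omega)$ is the endpoint of a path in the Cantor locus.
\end{cor}

\subsection{Main result 3: Convergence of conjugacies}

\begin{theorem}\label{thm:3}
Let $(f_\lambda)_{\lambda\in\D}$ be a $J$-stable holomorphic family of rational maps of degree $d\ge2$, with conjugacies $\phi_\lambda:J(f_0)\to J(f_\lambda)$. Suppose the family has a H\"older limit $f_*$ of degree $d$ at $\omega\in\Sone$. Then $\phi_\lambda(z)$ has a non-tangential limit $\phi_*(z)$ at $\omega$ for $\mu(f_0)$-almost every $z$. The map $\phi_*$ is an isomorphism of measure-preserving systems $(f_0,\mu(f_0))\to(f_*,\mu(f_*))$.
\end{theorem}

\begin{cor}\label{cor:conj}
For every $\omega\in\Sone$ and almost every $c\in X_\omega$, the conjugacies along the leaf $\sigma_c$ converge almost everywhere to an isomorphism between $Q_c$ and the limit map in $\Gamma_{\omega,\sigma_c(\omega)}$, each with its measure of maximal entropy.
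\end{cor}

Theorem \ref{thm:1} rests on showing that the bifurcation current has little mass near the hypersurface $|\lambda|=1$ (Proposition \ref{prop:annulus}). Theorems \ref{thm:2} and \ref{thm:3} both follow from Theorem \ref{thm:general}, in which injectivity comes from two incompatible estimates. At distance $2^{-k}$ from $\omega$, two typical leaves with the same limit must be within $e^{-ck^2}$ of each other (Lemma \ref{lem:shadow}). But no leaf can approach a typical leaf faster than $e^{-Ck\log k}$ (Lemma \ref{lem:sep}).

Both parts use the counting of inverse branches that goes back to Lyubich \cite{Ly}. It was brought to parameter spaces by Dujardin \cite{Du} and by De Th\'elin, Gauthier and Vigny \cite{DGV}. Proposition \ref{prop:branches} is a quantitative form of their argument. Almost everywhere convergence in the dynamical plane has a precedent in Przytycki's coding trees \cite{Pr}.

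\section{Marked points}

Let $\kappa$ be the Fubini--Study form of mass one. Distances, disks and derivatives in the dynamical sphere are spherical. For a disk $B$, we write $tB$ for the concentric disk with $t$ times the radius.

\subsection{Green functions}

\begin{definition}
Let $P\subset\C^N$ be open. A \emph{marked family} consists of non-degenerate homogeneous polynomial maps $F_{p,s}:\C^2\to\C^2$ of degree $d\ge2$ and of vectors $W_0(p,s)\neq0$, both holomorphic in $(p,s)\in P\times\C$. Let $f_{p,s}$ be the induced rational map, and let $w_j\in\CC$ be the projection of $W_j=F^j(W_0)$. We require that each $w_j(p,\cdot)$ be a rational function of degree at most $d^j$.
\end{definition}

Put $\varphi(p,s,[Z])=d^{-1}\log\|F_{p,s}(Z)\|-\log\|Z\|$ and
\[
g(p,s,z)=\sum_{i\ge0}d^{-i}\varphi(p,s,f^i_{p,s}(z)),\qquad g_j=g(p,s,w_j).
\]
Then $\mu(f_{p,s})=\kappa+dd^c_zg$. The plurisubharmonic functions
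\[
u_j=d^{-j}\log\|W_j\|=\log\|W_0\|+\sum_{i<j}d^{-i}\varphi(p,s,w_i)
\]
converge to $u=u_j+d^{-j}g_j$. Hence
\begin{equation}\label{eq:pull}
dd^cu_j=d^{-j}w_j^*\kappa,\qquad dd^cu=d^{-j}\,(w_j^*\kappa+dd^cg_j).
\end{equation}
We write $\nu_p=dd^c_su(p,\cdot)$. This measure depends continuously on $p$, for the vague topology.

Fix a closed ball $K\subset P$ and $R\ge2$. Constants may depend on $K$ and $R$. Choose $\Lambda\ge d$ so that $w_0$ and $(p,s,z)\mapsto(p,s,f_{p,s}(z))$ are $\Lambda$-Lipschitz, for the maximum metric, over a neighborhood of $K\times\{|s|\le R+4\}$. Then $w_j$ is $\Lambda^{j+1}$-Lipschitz there.

The $i$th terms of the series above are $O(d^{-i})$ and have Lipschitz constants $O(\Lambda^i)$. So $g$, $u$ and all the $u_j$ are $\alpha$-H\"older with a common constant, for some $\alpha\in(0,1]$. In particular
\begin{equation}\label{eq:frostman}
\nu_p(\overline B(s,r))\le Cr^\alpha\qquad(p\in K,\ |s|\le R,\ r\le1).
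\end{equation}

\subsection{Reminder on normal forms}

We use the family
\[
Q_{\lambda,b}(\zeta)=\frac{\zeta^2}{1+\lambda\zeta}+b,\qquad(\lambda,b)\in\C^2,
\]
marked by the critical point $0$. Its lift is
\[
F(Z_0,Z_1)=\big(Z_0^2+bZ_1(Z_1+\lambda Z_0),\ Z_1(Z_1+\lambda Z_0)\big),\qquad W_0=(0,1).
\]
The coordinates of $W_j$ have degree less than $2^j$ in each of $\lambda$ and $b$. So this is a marked family both with $(p,s)=(\lambda,b)$ and with $(p,s)=(b,\lambda)$. We write $\nu_\lambda=dd^c_bu$ and $\nu^b=dd^c_\lambda u$.

For $\lambda\ne0$, the substitution $z=-1-\lambda\zeta$ conjugates $Q_{\lambda,b}$ to
\[
G_{\lambda,a}(z)=\frac1\lambda\Big(z+a+\frac1z\Big),\qquad a=2-\lambda-\lambda^2b,
\]
and the marked critical point becomes $-1$. The fixed point $\infty$ has multiplier $\lambda$, and
\[
\sigma=\pi_\lambda(b):=b(4-2\lambda-\lambda^2b)=\big((\lambda-2)^2-a^2\big)/\lambda^2 .
\]
The map $z\mapsto-z$ conjugates $G_{\lambda,a}$ to $G_{\lambda,-a}$ and exchanges the critical points.

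\begin{lemma}\label{lem:lift}
For $\lambda\ne0$ we have $\mu_\lambda=2(\pi_\lambda)_*\nu_\lambda$. The leaves $\sigma_c$ lift under $\pi_\lambda$ to holomorphic functions $b_c:\D\to\C$ with $b_c(0)=c$, and
\begin{equation}\label{eq:lam}
dd^cu=\tfrac12\int[b_c]\,dm(c)\qquad\text{on }(\D\setminus\{0\})\times\C .
\end{equation}
\end{lemma}

\begin{proof}
By DeMarco's formula \cite{De}, $dd^cL=T_-+T_+$ in the $(\lambda,a)$-plane. Here $T_-=dd^cu$, and $T_+$ is its image under $a\mapsto-a$. This gives the first claim.

If $\sigma\in M^\lambda$, exactly one critical point is attracted to $\infty$. So $a\neq0$, and for exactly one of the two values of $a$ the critical point $-1$ is not attracted. This defines $b_c(\lambda)$. Attraction is an open condition, so the choice is locally constant along a leaf and $b_c$ is holomorphic. For small $\lambda$, the solution of $\pi_\lambda(b)=\sigma_c(\lambda)$ near $c$ gives a map close to $Q_c$ whose unmarked critical point is attracted. Hence it is $b_c(\lambda)$.

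Over the punctured disk, the two open sets where $+1$, respectively $-1$, is attracted cover the parameter space. On the first, $T_+=0$, and the lifts of the leaves are the graphs of the $b_c$. On the second, $T_-=0$, and these graphs are absent. Thus \eqref{eq:BB} gives \eqref{eq:lam}.
\end{proof}

\subsection{Loss of mass at infinity}

The loss of mass at roots of unity was studied by Berteloot and Gauthier \cite{BG}. We need the following exact value.

\begin{lemma}\label{lem:mass}
Let $\lambda\neq0$. If $\lambda$ is a root of unity of order $q\ge2$, then $2\nu_\lambda(\C)=1-(2^q-1)^{-1}$. Otherwise $2\nu_\lambda(\C)=1$.
\end{lemma}

\begin{proof}
Let $n_j$ be the degree of $w_j$ in $b$. The coordinates of $W_j$ have no common zero, so $u_j=2^{-j}n_j\log|b|+O(1)$ as $b\to\infty$. Also $|g|\le C\log|b|$ for $|b|\ge2$. Hence $u/\log|b|$ tends to $\lim2^{-j}n_j$, and this is the mass of $\nu_\lambda$.

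Put $z_j=G^j_{\lambda,a}(-1)$. As $a\to\infty$, induction gives
\[
z_j=a(\lambda^{-1}+\dots+\lambda^{-j})+O(1).
\]
If $\lambda$ has order $q\ge2$, then $z_{kq}$ tends to the $k$th iterate of $-1$ under $z+1/z$, which is finite and nonzero. So $z_j$ has at $a=\infty$ a pole of order $e_j\in\{0,1\}$ and no zero. We have $e_j=0$ exactly when $j=0$, or when $\lambda$ has order $q\ge2$ and $q$ divides $j$.

The finite poles of $z_{j+1}$ are the finite poles and zeros of $z_j$, with the same multiplicities. Therefore $n_{j+1}-e_{j+1}=2(n_j-e_j)+e_j$, and $\lim2^{-j}n_j=\sum_i2^{-i-1}e_i$.
\end{proof}

\section{Inverse branches}

\subsection{Regular branches in the parameter}

Consider a marked family, with $p\in K$ and $j\ge1$. For small $r$, cover $\CC$ by $O(r^{-2})$ disks $D_i$ of radius $r$ so that the disks $8D_i$ have bounded overlap. A holomorphic inverse branch $\psi:8D_i\to\C$ of $w_j(p,\cdot)$ is \emph{regular} if
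\[
\|\psi'\|\le C_0d^{-j/2}/r\quad\text{on }4D_i .
\]
There are at most $Cd^jr^{-2}$ branches in all. Let $E(p,j,r)$ be the set of $s$ with $|s|\le R$ that lie in $\psi(D_i)$ for no regular branch $\psi$.

\begin{prop}\label{prop:branches}
For a suitable $C_0$ we have $\nu_p(E(p,j,r))\le C(r^\alpha+d^{-j}r^{-2})$.
\end{prop}

\begin{proof}
If $w_j$ is constant, \eqref{eq:pull} gives $\nu_p(\{|s|\le R\})\le Cd^{-j}$. So assume it is not. For a component $V\subset\CC$ of $w_j^{-1}(8D_i)$, let $k(V)$ be the degree of $w_j$ on $V$, and let $A(V)$ be the area of $V\cap\{|s|<R+2\}$. We first show that
\begin{equation}\label{eq:comp}
\nu_p\big(V\cap w_j^{-1}(D_i)\cap\{|s|\le R\}\big)\le Cd^{-j}r^\alpha\big(k(V)+r^{-2}A(V)\big).
\end{equation}
Cover $\{|s|\le R\}$ by disks $\Delta$ of radius $r$ whose doubles have bounded overlap. Take a cutoff $\chi$ equal to $1$ on $\Delta\times D_i$ and supported in $2\Delta\times2D_i$, with second derivatives $O(r^{-2})$. The function $\chi(s,w_j(s))\mathbf 1_V(s)$ is smooth with compact support. Integrate it against \eqref{eq:pull}, subtract a constant from $g$, and integrate by parts. Since $g$ oscillates by $O(r^\alpha)$ on the support of $\chi$, the result is at most
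\[
Cd^{-j}r^{\alpha-2}\int_{V\cap2\Delta}(dd^c|s|^2+w_j^*\kappa).
\]
Summing over $\Delta$ gives \eqref{eq:comp}.

Call $V$ \emph{bad} if it contains $\infty$ or a critical point of $w_j$, or if $A(V)>d^{-j}$. By the Riemann--Hurwitz formula, $V$ contains at least $k(V)-1$ critical points. There are fewer than $2d^j$ critical points, and each point lies in boundedly many of the sets $V$. Hence $\sum A(V)\le C$, and the sum of $k(V)$ over the bad components is at most $Cd^j$. By \eqref{eq:comp}, the bad components carry mass at most $C(r^\alpha+d^{-j}r^{-2})$.

Any other component is the image of an inverse branch $\psi:8D_i\to\C$. If $\psi(D_i)$ meets $\{|s|\le R\}$, the Koebe theorems and the bound $A(V)\le d^{-j}$ show that $\psi$ is regular.
\end{proof}

\subsection{Non-concentration near curves}

The proof of the next lemma follows the usual pattern for self-conformal measures. A random backward orbit takes the place of an iterated function system.

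\begin{lemma}\label{lem:flat}
Let $f_*$ be a rational map of degree $d\ge2$ with a repelling cycle of non-real multiplier, and let $A\ge1$ be an integer. The following holds for all $f$ near $f_*$ and all small $\varepsilon$, with a uniform constant $C$. Let $U$ be a small disk of radius at least $|\log\varepsilon|^{-A}$. Let $\Phi:2U\to\C$ be univalent, with $\|\Phi'\|=1$ at the center. Then
\[
\mu(f)\{y\in U:|\re\Phi(y)|\le\varepsilon\}\le C|\log\varepsilon|^{-A}.
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(f)$, and let $\Lambda\ge d$ bound $\|f'\|$.

\emph{Step 1: choice of disks.} Fix $l_0$ with $\sum_{l>l_0}(2d-2)d^{1-l}\le1/2$. Choose an iterated preimage $y_*$ of the given cycle that is not a critical value of $f_*^{l_0}$. Choose a disk $\widetilde D$ centered at $y_*$ such that the closure of $2\widetilde D$ contains no such critical value.

Since the multiplier is not real, $J(f_*)$ contains arbitrarily small triples $y_*,y',y''$ whose shapes converge to a non-degenerate triangle. Take a very small triple. Let $D\subset\widetilde D$ be a disk of comparable size centered at $y_*$ and containing the triple. Let $D_1,D_2,D_3\subset D$ be much smaller disks around the three points. By the Koebe distortion theorem, a univalent $\Psi:\widetilde D\to\C$ is nearly affine on $D$. Consequently
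\begin{equation}\label{eq:tri}
|\re\Psi|\ge c\,\|\Psi'(y_*)\|\quad\text{on at least one of }D_1,D_2,D_3 .
\end{equation}

For $f$ near $f_*$, the disk $2\widetilde D$ contains no critical value of $f^{l_0}$, and $\mu(D_i)\ge c$. Also $J(f)\subset f^{l_1}(D)$ for some fixed $l_1$. Indeed, a high iterate of $f_*$ maps $D$ over any given compact set free of exceptional points, and exceptional points are superattracting.

A \emph{piece} of order $i$ is a set $h(D)$, where $h$ is an inverse branch of $f^i$ defined on $2\widetilde D$. Its \emph{scale} is $\|h'(y_*)\|$, rounded to a power of $2$. Its measure is $d^{-i}\mu(D)$.

\emph{Step 2: most points lie in pieces of many scales.} Let $y_0$ have law $\mu$, and put $y_i=f^i(y_0)$. Read backwards, this is a Markov chain in which $y_{i-1}$ is a uniformly chosen preimage of $y_i$.

Given $y_i\in D$, follow the inverse branch along the chain. Distinct branches have disjoint images, and $f$ has at most $2d-2$ critical values. So the probability that the branch extends to $2\widetilde D$ for $l-1$ steps, but not for $l$ steps, is at most $(2d-2)d^{1-l}$. It is zero for $l\le l_0$. By area and the Koebe theorem, the probability that the branch extends for $l$ steps and has derivative larger than $Cd^{-l/4}$ on $D$ is at most $d^{-l/2}$.

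Divide the times in $[n,2n]$ into blocks of length $l_1+\lceil\sqrt n\rceil$. Call a block successful if the chain is in $D$ after its first $l_1$ backward steps, and the branch from there extends to $2\widetilde D$ for the remaining steps. Whatever happened at later times, this has probability at least $d^{-l_1}/2$. So, outside a set $Z_n$ of measure $O(e^{-c\sqrt n})$, both of the following hold.
\begin{itemize}
\item There are at least $c\sqrt n$ successful blocks.
\item Every branch that starts in $D$ at a time $i\le2n$ and extends for $\lceil\sqrt n\rceil$ steps extends back to time $0$. After $l\ge\sqrt n$ steps its derivative is at most $Cd^{-l/4}$.
\end{itemize}
Each successful block then gives a piece containing $y_0$. By the chain rule, different blocks give different scales when $n$ is large. Thus every point outside $Z_n$ lies in pieces of at least $c\sqrt n$ different scales, all between $c\Lambda^{-2n}$ and $Cd^{-n/4}$.

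\emph{Step 3: pieces put mass outside the strip.} For $1\le\varrho\le3/2$, put
\[
S(\varepsilon,\varrho)=\{y\in\varrho U:|\re\Phi(y)|\le\varepsilon\}.
\]
Take $n$ maximal so that all scales in Step 2 are at least $\varepsilon$. Then $n\asymp|\log\varepsilon|$, and these scales are at most $\varepsilon^c$, which is far smaller than the radius of $U$. Put $\varrho'=\varrho+1/(4A)$.

Suppose a piece $h(D)$ of scale $t$ meets $S(\varepsilon,\varrho)$. Apply \eqref{eq:tri} to $\Phi\circ h$. Since $\|\Phi'\|\asymp1$ near the piece, one of the sets $h(D_i)$ lies in the shell
\[
\Sigma_t=\{y\in\varrho'U:ct\le|\re\Phi(y)|\le Ct\}.
\]
So a definite proportion of the measure of the piece lies in $\Sigma_t$.

From these pieces of scale $t$, select a disjoint family greedily, by increasing order. Every piece meets a selected one of no larger order. Pieces of equal order are disjoint and contain disks of radius $ct$, so boundedly many of each order meet a given selected piece. Summing a geometric series over the orders, we find that the union of all these pieces has measure at most $C\mu(\Sigma_t)$.

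The shells have bounded overlap. Summing over $t$ and using Step 2,
\[
\mu(S(\varepsilon,\varrho))\le C|\log\varepsilon|^{-1/2}\,\mu(S(\varepsilon^c,\varrho'))+Ce^{-c\sqrt{|\log\varepsilon|}} .
\]
Applying this inequality $2A$ times, starting from $\varrho=1$, proves the lemma.
\end{proof}

\begin{prop}\label{prop:annulus}
Let $I\subset\Sone\setminus\{\pm1\}$ be a compact arc. For the family $Q_{\lambda,b}$ and small $\delta$, uniformly in $|b|\le R$,
\[
\nu^b\{\lambda:\dist(\lambda,I)\le\delta\}\le C|\log\delta|^{-5}.
\]
\end{prop}

\begin{proof}
Eremenko and van Strien \cite{ES} proved that a rational map whose repelling multipliers are all real is a Latt\`es map or has its Julia set in a circle. A map with a fixed point of multiplier $\lambda\in I$ is not Latt\`es. If its Julia set lay in a circle, the circle would be invariant and there would be no Siegel disk. The fixed point would then lie on the circle and have a real multiplier. So Lemma \ref{lem:flat} applies, and by compactness it applies uniformly near $I\times\{|b|\le R\}$.

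Fix $b$ and use $\lambda$ as the parameter $s$. Let $j$ be maximal with $\Lambda^{j+1}\le\delta^{-1/2}$, and put
\[
r=j^{-5/\alpha},\qquad\varepsilon=2^{-j\alpha/8},\qquad A=\lceil5+10/\alpha\rceil .
\]
By Proposition \ref{prop:branches}, the exceptional set has measure $O(j^{-5})$.

Let $\psi$ be a regular branch such that $\psi(D_i)$ comes within $\delta$ of $I$. Let $\Phi$ be $\log\psi$ divided by the norm of its derivative at the center. It is univalent on $4D_i$. Since $\|\psi'\|\ge\Lambda^{-j-1}\ge\delta^{1/2}$, the points of $D_i$ that are mapped within $\delta$ of $\Sone$ satisfy $|\re\Phi|\le C\delta^{1/2}\le\varepsilon/2$.

By \eqref{eq:pull}, the measure $2^j\psi^*\nu^b$ equals $\kappa+dd^c\big(g(b,\psi(y),y)\big)$. On $4D_i$, this potential differs by $O(2^{-j\alpha/2})$ from that of $\mu(Q_{\lambda',b})$, where $\lambda'$ is the image of the center. Take a cutoff equal to $1$ on $D_i\cap\{|\re\Phi|\le\varepsilon/2\}$ and supported in $2D_i\cap\{|\re\Phi|\le\varepsilon\}$, with second derivatives $O(\varepsilon^{-2})$. Integration by parts and Lemma \ref{lem:flat} show that this branch contributes at most
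\[
C2^{-j}\big(j^{-A}+\varepsilon^{-2}2^{-j\alpha/2}\big)\le C2^{-j}j^{-A}.
\]
There are at most $C2^jr^{-2}$ branches, so the total is $O(j^{-5})$.
\end{proof}

\section{Laminated families}

\begin{definition}
Consider a marked family and a holomorphic map $p:D\to P$ on an open set $D\subset\C$. A \emph{lamination over $p$} consists of a Borel set $X\subset\CC$, a measure $\rho$ on $X$ of mass at most one, and a Borel family of holomorphic functions $h_x:D\to\C$, $x\in X$. We require that the graphs be pairwise disjoint and that
\[
T:=dd^c\,u(p(\lambda),s)=\int[h_x]\,d\rho(x).
\]
A \emph{chain converging to $p_*\in P$} is a sequence of disks $B_k$ with centers $\lambda_k$ such that $4B_k\subset D$, $\lambda_{k+1}\in B_k$, and $\sup_{4B_k}|p-p_*|$ tends to zero exponentially in $k$.
\end{definition}

For each $\lambda$, the map $x\mapsto h_x(\lambda)$ sends $\rho$ to $\nu_{p(\lambda)}$. This follows for almost every $\lambda$ by wedging with $dd^c|\lambda|^2$, and then for every $\lambda$ by continuity.

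\begin{theorem}\label{thm:general}
Given a lamination and a chain converging to $p_*$, for $\rho$-almost every $x$ the sets $h_x(B_k)$ converge to a point $h_x^*\in\CC$. The convergence is exponentially fast when $h_x^*$ is finite. On the set where it is finite, $x\mapsto h_x^*$ sends $\rho$ to $\nu_{p_*}$ and is injective off a null set.
\end{theorem}

\subsection{Typical leaves move slowly}

\begin{lemma}\label{lem:area}
Let $h:3B\to\C$ be holomorphic, with $|h|\le R$ at some point of $B$. Suppose that $h(3B)\cap\{|s|\le R+2\}$ has area at most $t^2$, where $t\le1/2$. Then $h$ oscillates by at most $Ct$ on $2B$.
\end{lemma}

\begin{proof}
Let $s_0\in h(B)$ with $|s_0|\le R$. The function $h$ omits a value in each of the two disks of radius $t$ centered at $s_0\pm2t$. Apply Schottky's theorem.
\end{proof}

\begin{prop}\label{prop:osc}
There are $C,\gamma>0$ with the following property. Suppose that $4B\subset D$, and that $p(4B)\subset K$ has diameter at most $\delta<1$. Then for each $j$ there is a set $Y_j$ with $\rho(Y_j)\le C\delta^\gamma$ such that, if $x\notin Y_j$ and $|h_x|\le R$ somewhere on $B$, both $h_x$ and $w_j(p,h_x)$ oscillate by at most $C\delta^\gamma$ on $B$.
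\end{prop}

The constants do not depend on $j$.

\begin{proof}
We may assume that $\delta$ is small and that $B$ is the unit disk. Pull all functions back by $p$. Put $\beta_\lambda=dd^c|\lambda|^2$, $\beta_s=dd^c|s|^2$ and $\theta_j=dd^cu_j$. Let $\Omega=\frac72B\times\{|s|<R+3\}$. On $\frac72B$ we have $|p'|\le C\delta$.

The functions $u$ and $u_j$ are bounded, and for fixed $s$ they oscillate by $O(\delta^\alpha)$. Estimating their Laplacians in one variable at a time gives
\begin{equation}\label{eq:masses}
\int_\Omega(T+\theta_j)\wedge\beta_s\le C\delta^\alpha,\qquad\int_\Omega\theta_j\wedge\beta_\lambda\le C .
\end{equation}

Fix a cutoff $\chi$ supported in $\Omega$ and equal to $1$ on $3B\times\{|s|\le R+2\}$. Since $w_j^*\kappa\wedge w_j^*\kappa=0$, equation \eqref{eq:pull} gives
\[
\int\chi\,T\wedge w_j^*\kappa=\int\chi\,dd^cg_j\wedge\theta_j .
\]
Write $g=g'+g''$, where $\|g'\|_{C^2}\le C\eta^{-2}$ and $|g''|\le C\eta^\alpha$, and write $g_j=g_j'+g_j''$ accordingly. Then
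\[
dd^cg_j'\le C\eta^{-2}(\delta^2\beta_\lambda+\beta_s+w_j^*\kappa).
\]
By \eqref{eq:masses}, the term $g_j'$ contributes at most $C\eta^{-2}\delta^\alpha$. After integration by parts, the term $g_j''$ contributes at most $C\eta^\alpha$. Taking $\eta=\delta^{\alpha/4}$ and $3\gamma=\alpha^2/4$, we obtain
\[
\int\chi\,T\wedge(\beta_s+w_j^*\kappa)\le C\delta^{3\gamma}.
\]

Let $Y_j$ be the set of $x$ for which the integral of $\chi(\beta_s+w_j^*\kappa)$ over the graph of $h_x$ exceeds $\delta^{2\gamma}$. Then $\rho(Y_j)\le C\delta^\gamma$. For $x$ as in the statement, Lemma \ref{lem:area} bounds the oscillation of $h_x$ on $2B$. In particular $\chi=1$ on the graph over $2B$.

So $w=w_j(p,h_x)$ covers a spherical area $O(\delta^{2\gamma})$ on $2B$, counted with multiplicity. It therefore omits a value in each of three fixed, separated disks. By Montel's theorem, $w$ maps every disk of some fixed radius centered in $B$ into a hemisphere. The mean value inequality on these disks gives $\|w'\|\le C\delta^\gamma$ on $B$.
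\end{proof}

\subsection{Shadowing forces leaves together}

\begin{lemma}\label{lem:shadow}
Let $p\in K$, let $r$ be small, and let $J\le N$ satisfy $d^{J/2}\ge r^{-2}$. Suppose that $|s|\le R$ and that $s\notin E(p,j,r)$ for $J\le j\le N$. Suppose also that
\[
|s'-s|\le\eta,\qquad\dist(w_j(p,s'),w_j(p,s))\le\eta\quad(J\le j\le N),
\]
where $(C_0+\Lambda^{J+1})\eta<r$. Then $|s'-s|\le d^{-N/2}$.
\end{lemma}

\begin{proof}
We suppress $p$. Let $U_j$ be the disk of radius $r$ about $w_j(s)$, and let $\psi_j$ be a regular branch with $\psi_j(w_j(s))=s$ that is defined on $U_j$. Its Lipschitz constant there is at most $C_0d^{-j/2}/r\le1$. A path that starts at $s$, and whose image under $w_j$ stays in $U_j$, lies in $\psi_j(U_j)$.

We show by induction that $s'\in\psi_j(U_j)$. For $j=J$, use the segment $[s,s']$. Suppose it holds for some $j<N$. The image under $\psi_j$ of the geodesic from $w_j(s)$ to $w_j(s')$ is a path from $s$ to $s'$. This path and its image under $w_j$ both have diameter at most $\eta$. So its image under $w_{j+1}$ has diameter at most $\Lambda\eta<r$, and the claim holds for $j+1$.

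For $j=N$ we get $|s'-s|\le C_0d^{-N/2}\eta/r\le d^{-N/2}$.
\end{proof}

\subsection{Leaves cannot approach quickly}

The Harnack inequality alone would let the logarithm of the distance between two leaves grow exponentially along a chain. We do better by measuring closeness in terms of mass.

\begin{lemma}\label{lem:sep}
For $\rho$-almost every $x$ such that $h_x(\lambda_k)$ is bounded, the following holds. If $y\in X\setminus\{x\}$ and $r_k=|h_y(\lambda_k)-h_x(\lambda_k)|$ tends to zero, then $\log(1/r_k)=O(k\log k)$.
\end{lemma}

\begin{proof}
Put $s_k=h_x(\lambda_k)$, $\nu_k=\nu_{p(\lambda_k)}$, and
\[
M_k=\nu_k(\overline B(s_k,r_k)).
\]
For almost every $x$, each $s_k$ lies in the support of $\nu_k$, so $0<M_k\le1$.

For $z\ne x,y$, the function $(h_z-h_x)/(h_y-h_x)$ omits $0$, $1$ and $\infty$ on $4B_k$. By Schottky's theorem, if its modulus is at most $1$ at $\lambda_k$, then it is at most an absolute constant $H\ge1$ at $\lambda_{k+1}$. Since each $\nu_k$ is the image of $\rho$,
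\begin{equation}\label{eq:rank}
M_k\le\nu_{k+1}(\overline B(s_{k+1},Hr_{k+1})).
\end{equation}

Next we use a standard covering estimate. For any measure $\nu$ on $\C$ of mass at most one, and any $t,A>0$,
\[
\nu\big\{s:\nu(\overline B(s,2Ht))>A\,\nu(\overline B(s,t))\big\}\le C/A .
\]
To see this, tile the plane by squares of diameter $t$. A square containing such a point has less than $1/A$ times the mass of its $2Ht$-neighborhood, and these neighborhoods have bounded overlap.

Apply the estimate to $\nu_k$ with $t=2^{-i}$ and $A=(ik)^2$. By the Borel--Cantelli lemma, for almost every $x$, all large $k$ and all $i\ge1$,
\[
\nu_k(\overline B(s_k,2H2^{-i}))\le(ik)^2\,\nu_k(\overline B(s_k,2^{-i})).
\]
None of the conditions imposed on $x$ involves $y$.

For large $k$, choose $i$ with $2^{-i}\le r_{k+1}<2^{1-i}$, and put $\ell_k=\log(1/M_k)$. Then \eqref{eq:rank} gives $M_k\le(i(k+1))^2M_{k+1}$. Together with \eqref{eq:frostman}, it also gives $i\le C(1+\ell_k)$. Hence
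\[
\ell_{k+1}\le\ell_k+2\log(k+1)+2\log(1+\ell_k)+C .
\]
This yields successively $\log(1+\ell_k)=O(k)$, then $\ell_k=O(k^2)$, and then $\ell_k=O(k\log k)$. The bound $i\le C(1+\ell_k)$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

Let $K$ be a closed ball about $p_*$, and discard finitely many disks so that $p(4B_k)\subset K$. We impose the conditions below for each integer $R$.

Apply Proposition \ref{prop:osc} to $B_k$, for all $j\le k^2$. The exceptional measures are summable in $k$. So there is $\tau>0$ such that, for almost every $x$ and all large $k$:
\begin{quote}
$(*)$ If $|h_x|\le R$ somewhere on $B_k$, then $h_x$ and all the functions $w_j(p,h_x)$ with $j\le k^2$ oscillate by at most $e^{-\tau k}$ on $B_k$.
\end{quote}
If $h_x(B_k)$ meets $\{|s|\le R-1\}$ for infinitely many $k$, then $(*)$ applies to all later disks, and the sets $h_x(B_k)$ converge exponentially fast. If this happens for no $R$, they converge to $\infty$. Dominated convergence and the continuity of $p\mapsto\nu_p$ show that the finite limits have distribution $\nu_{p_*}$.

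Put $r(k)=k^{-4/\alpha}$. Let $J_k=O(\log k)$ be minimal with $d^{J_k/2}\ge r(k)^{-2}$. By Proposition \ref{prop:branches}, the union of the sets $E(p(\lambda_k),j,r(k))$ over $J_k\le j\le k^2$ has $\nu_{p(\lambda_k)}$-measure $O(k^{-2})$. So, for almost every $x$, the point $h_x(\lambda_k)$ avoids this union for all large $k$.

Suppose $x\ne y$ satisfy all these conditions and the conclusion of Lemma \ref{lem:sep}, and that $h_x^*=h_y^*=s_*$ with $|s_*|<R-1$. Sum $(*)$ along the chain from $k$ onwards. For $j\le k^2$, both $w_j(p,h_x)$ and $w_j(p,h_y)$, evaluated at $\lambda_k$, lie within $Ce^{-\tau k}$ of $w_j(p_*,s_*)$. Likewise $h_x(\lambda_k)$ and $h_y(\lambda_k)$ lie within $Ce^{-\tau k}$ of $s_*$.

Since $\Lambda^{J_k}/r(k)$ grows only polynomially, Lemma \ref{lem:shadow} applies with $N=k^2$ for all large $k$. It gives
\[
|h_x(\lambda_k)-h_y(\lambda_k)|\le d^{-k^2/2}.
\]
This contradicts Lemma \ref{lem:sep}. \qed

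\section{Proofs of Main Theorems}

A \emph{Whitney disk} is a disk with center $\lambda\in\D$ and radius $(1-|\lambda|)/8$.

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $I\subset\Sone\setminus\{\pm1\}$ be a compact arc, and let $A_n$ be the set of $\lambda\in\D$ within $2^{-n}$ of $I$. Let $a_n(c)$ be the area of $b_c(A_n)\cap\{|b|\le R+2\}$, counted with multiplicity. Wedge \eqref{eq:lam} with $dd^c|b|^2$ and apply Proposition \ref{prop:annulus}. This gives
\[
\int a_n(c)\,dm(c)\le C\sup_{|b|\le R+2}\nu^b(A_n)\le Cn^{-5}.
\]
Hence, for almost every $c$, we have $a_n(c)\le n^{-3}$ for all large $n$.

Let $I'$ be a compact arc in the interior of $I$. Consider a Whitney disk of radius about $2^{-n}$ near $I'$, on which $|b_c|\le R$ somewhere. By Lemma \ref{lem:area}, $b_c$ oscillates on it by $O(n^{-3/2})$.

Two points of $\D$ at distance $t$ can be joined by a sequence of overlapping Whitney disks of radius $O(t)$, with boundedly many of each dyadic size. So if two points near $I'$ are at a small distance $t$, and $|b_c|\le R-1$ at one of them, then the values of $b_c$ differ by $O(|\log t|^{-1/2})$.

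Let $R$ range over the integers, and let $I$ and $I'$ range over countably many arcs. We conclude that, for almost every $c$, the function $b_c$ is uniformly continuous in the spherical metric near each point of $\Sone\setminus\{\pm1\}$. The same is then true of $\sigma_c=\pi_\lambda(b_c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Lemma \ref{lem:lift}, the functions $b_c$ and the measure $m/2$ form a lamination over $p(\lambda)=\lambda$ on $\D\setminus\{0\}$. Each dyadic part of a Stolz angle at $\omega$ is covered by boundedly many Whitney disks. Listing these in order, with repetitions, we cover the tip of the angle by a chain with $\log(1/|\lambda_k-\omega|)\asymp k$.

Apply Theorem \ref{thm:general} to countably many Stolz angles. Almost every $b_c$ has a non-tangential limit $b_c(\omega)$, which is a H\"older limit when finite. On the set where it is finite, $c\mapsto b_c(\omega)$ is injective off a null set and sends $m$ to $2\nu_\omega$.

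By Lemma \ref{lem:mass}, the limit is finite almost everywhere unless $\omega=e^{2\pi ip/q}$ with $q\ge2$. In that case it is infinite on a set of measure $(2^q-1)^{-1}$. Petersen \cite{Pe} proved that $\sigma_c(\lambda)\to\infty$ as $\lambda\to\omega$ radially, for $c\in M_{-p/q}$. This limb has harmonic measure $(2^q-1)^{-1}$ \cite{DH}. So in all cases the set of finite limits is $X_\omega$, up to a null set. By Lemma \ref{lem:lift}, the limits $\sigma_c(\omega)=\pi_\omega(b_c(\omega))$ have distribution $\mu_\omega$.

It remains to show that $\pi_\omega$ is injective on a set of full $\nu_\omega$-measure. We use the fact that the marked critical value almost surely satisfies the Collet--Eckmann condition. This is a result of the type proved in \cite{DGV}, and we include the short deduction.

Apply Proposition \ref{prop:branches} with $r=j^{-2/\alpha}$, and then the Borel--Cantelli lemma. For $\nu_\omega$-almost every $b$, the derivatives $\xi_j=\partial_bw_j$ grow exponentially. The chain rule gives
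\[
\|Q_{\omega,b}'(w_j)\|\,\|\xi_j\|\ge\|\xi_{j+1}\|-C .
\]
The functions $w_j$, $j\geq1$, are non-constant, so only countably many $b$ have a critical point in the orbit of $w_1$. These form a null set by \eqref{eq:frostman}. For the remaining $b$, multiplying the inequalities shows that $\|(Q_{\omega,b}^n)'(w_1)\|$ grows exponentially.

Suppose two distinct such parameters had the same image under $\pi_\omega$. The corresponding maps are conjugate with their critical points exchanged. So one map would satisfy the Collet--Eckmann condition at both critical values. By Graczyk and Smirnov \cite{GS}, such a map has no parabolic point, Cremer point or Siegel disk. This contradicts $|\omega|=1$.

Finally, an injective Borel map between standard Borel spaces has a Borel inverse on its image. Hence $c\mapsto\sigma_c(\omega)$ is an isomorphism of measure spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:access}]
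By S\l odkowski's theorem \cite{Sl}, the motion extends to a continuous family of homeomorphisms $H_\lambda:\C\to\C$ with $H_\lambda(4c)=\sigma_c(\lambda)$. Each maps the unbounded component $\mathcal R^0$ of $\C\setminus\partial M^0$ onto $\mathcal R^\lambda$.

For almost every $c$ there is a path $\ell:(0,1]\to\mathcal R^0$ with $\ell(0^+)=4c$. Choose a continuous function $\varepsilon(t)>0$ so small that
\[
|H_{t\omega}(\ell(\varepsilon(t)))-\sigma_c(t\omega)|\le1-t\qquad(0\le t<1).
\]
The path $t\mapsto(t\omega,H_{t\omega}(\ell(\varepsilon(t))))$ lies in $\mathcal R$ and ends at $(\omega,\sigma_c(\omega))$. Now apply Theorem \ref{thm:2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $P$ be a small coordinate ball about $f_*$ in the space of rational maps of degree $d$, on which a repelling periodic point of $f_*$ persists. Conjugating by M\"obius maps that depend holomorphically on the point of $P$, we may put this periodic point at $\infty$. Take holomorphic lifts $F_p$, independent of $s$, and put $W_0=(s,1)$. This is a marked family, and $\nu_p$ is the measure of maximal entropy.

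Cover the tip of a Stolz angle by Whitney disks $B_k$ as before, and put $D=\bigcup4B_k$. Since the limit is H\"older, these disks form a chain for $p(\lambda)=f_\lambda$ converging to $f_*$. Over $D$, the point $\infty$ is one leaf of the motion of the Julia set. All other leaves $h_x(\lambda)=\phi_\lambda(x)$ are therefore finite.

Put $\rho=\mu(f_0)$. By uniqueness of the measure of maximal entropy, $\phi_\lambda$ sends $\rho$ to $\mu(f_\lambda)$. The Riesz representation then gives
\[
u(p(\lambda),s)=\int\log|s-h_x(\lambda)|\,d\rho(x)+v(\lambda),
\]
where $v(\lambda)=\lim d^{-n}\log\|F^n_{p(\lambda)}(1,0)\|$. Since $\infty$ is periodic, $v$ is harmonic. So the $h_x$ form a lamination.

By Theorem \ref{thm:general}, the limit $\phi_*$ exists almost everywhere. It is almost surely finite, because $\nu_{p_*}$ has mass one. It is injective off a null set and sends $\rho$ to $\mu(f_*)$. Since $\rho$ is invariant, the identity $\phi_\lambda\circ f_0=f_\lambda\circ\phi_\lambda$ passes to the limit almost everywhere.
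\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
Consider the family $Q_{\lambda,b_c(\lambda)}$, $\lambda\in\D$, which starts at $Q_c$. One critical point is attracted to $\infty$. The orbit of the other omits a neighborhood of $\infty$, locally uniformly in $\lambda$. Both critical orbits are therefore normal families, so the family is $J$-stable \cite{MSS}. For almost every $c\in X_\omega$ it has a H\"older limit of degree two, by the proof of Theorem \ref{thm:2}. Apply Theorem \ref{thm:3}.
\end{proof}

\end{document}
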